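\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\operatorname{poly}}

\title{Optimal Algorithms on Both Sides of the Sharp Threshold\\ for the Distributed Lov\'asz Local Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the distributed Lov\'asz Local Lemma (LLL), the nodes of a network choose values for independent random variables so that no bad event occurs. Each event has probability at most $p$ and shares variables with at most $d$ others. Brandt, Maus and Uitto [PODC'19] found a sharp threshold at $p=2^{-d}$. Below it, $O(\poly d+\log^* n)$ rounds suffice. At and above it, $\Omega(\log n)$ deterministic and $\Omega(\log\log n)$ randomized rounds are necessary. This left two gaps: the dependence on $d$ below the threshold, and a matching algorithm above it.

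We close both gaps for every exponential criterion $p\le 2^{-cd}$ when each variable affects at most two events. For $c>1$ we give a deterministic $O(\log^* n)$-round algorithm \emph{with no dependence on $d$}. For $0<c\le1$ and all sufficiently large $d$ we give algorithms with $O(\log n)$ deterministic and $O(\log\log n)$ randomized rounds. All three bounds are optimal. The last is the running time conjectured by Chang and Pettie for polynomial criteria, obtained here for exponential criteria and unbounded degrees.

The result below the threshold extends to variables that affect more events. If events depend on $k$ variables and variables affect $r$ events, then $O(\log^* n)$ rounds suffice for $p\le r^{-(1+\eps)k}$, uniformly in $k$ and $r$, and the exponent is sharp. With no restriction on $k$ and $r$, they suffice for $p\le(4+\eps)^{-d}$. Our main tool is an $O(\log^* n)$-round reduction from arbitrary events to a constant number of rounds of linear constraints.
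\end{abstract}

\section{Introduction}

Many combinatorial objects are best described by a random experiment and a list of things that must not go wrong. The Lov\'asz Local Lemma \cite{EL75} guarantees a successful outcome when each bad event is unlikely and interacts with few others: if every event has probability at most $p$ and depends on at most $d$ other events, then $ep(d+1)\le1$ suffices. Moser and Tardos \cite{MT10} showed how to find such an outcome efficiently, also in a distributed setting. The LLL has since become a central problem of distributed graph algorithms. On bounded-degree graphs it is complete for the locally checkable problems of sublogarithmic randomized complexity \cite{CP19}.

\paragraph{Distributed LLL.}
An instance consists of $n$ bad events over independent random variables with finite ranges. The events are the nodes of the \emph{dependency graph}, and two events are adjacent if they share a variable. We work in the $\mathsf{LOCAL}$ model on this graph: nodes have unique identifiers, communicate in synchronous rounds, and have no limits on message size or computation. Each node outputs values for its variables. Neighbors must agree on shared variables, and no bad event may occur. Randomized algorithms must succeed with high probability.

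We call an instance a \emph{$(k,r,p)$-instance} if every event depends on at most $k$ variables, every variable affects at most $r$ events, and every event has probability at most $p$. We call $r$ the \emph{rank} and assume $r\ge2$. The nodes know $n$ and the parameters of the criterion.

The input of a node is a bit string. It contains the node's identifier, the truth table of its event, and a \emph{description} of each of its variables. A description consists of a unique name, a rational distribution, and the identifiers of the events that the variable affects. The nodes know a bound $L\ge\max\{k,r,d\}$ on the input length. \emph{We assume throughout that $\log^* L=O(\log^* n)$.} This allows, for example, $L=2^{2^n}$. Without the assumption, all our upper bounds hold with an additional term $O(\log^* L)$, except that in Corollary~\ref{cor:derand} the factor $\log^* n$ becomes $\log^* L$.

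\paragraph{Criteria vs.\ Time.}
Every LLL criterion requires $\Omega(\log^* n)$ rounds \cite{CPS17}. Sinkless orientation is an instance of rank two with $p=2^{-d}$. For every fixed $d\ge3$ it requires $\Omega(\log n)$ deterministic and $\Omega(\log\log n)$ randomized rounds \cite{BFH16,CKP19}. Brandt, Maus and Uitto \cite{BMU19} showed that this is exactly where hardness begins. For $p<2^{-d}$ they gave deterministic algorithms with $O(d+\log^* n)$ rounds for rank two and $O(d^2+\log^* n)$ rounds for rank three. Brandt, Grunau and Rozho\v{n} \cite{BGR20} extended the second bound to every rank.

These algorithms fix the variables of an event one after another, so they are fast only when $d$ is small. Above the threshold, algorithms that match the lower bounds were known for particular problems \cite{GS17,GHK20} and for tree-structured instances \cite{CHL20}. For arbitrary events on arbitrary graphs, the known bounds were $\poly\log n$ deterministic and $\poly\log\log n$ randomized rounds. We study the following question.
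\begin{quote}\itshape
What is the exact complexity of the LLL under the criterion $p\le2^{-cd}$, and does it depend on the degree?
\end{quote}

\paragraph{Our Contributions.}
We answer the question for the basic setting of \cite{BMU19}, in which the variables sit on the edges of the dependency graph.

\begin{theorem}\label{thm:edge}
Fix $c>0$, and consider instances of rank two with $p\le2^{-cd}$.
\begin{enumerate}
\item[(a)] If $c>1$, they can be solved deterministically in $O(\log^* n)$ rounds, for every $d$.
\item[(b)] If $c\le1$, there is a constant $d_0$ such that for every $d\ge d_0$ they can be solved in $O(\log n)$ deterministic rounds and in $O(\log\log n)$ randomized rounds.
\end{enumerate}
The constants depend only on $c$. In particular, $d$ may grow with $n$.
\end{theorem}

By the lower bounds above, all three running times are optimal already for constant $d$. Thus exponential criteria give rise to exactly two complexities. Some condition $d\ge d_0$ is needed in (b), because for small $c$ and $d$ there may be no solution.

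\paragraph{Beyond Two Events per Variable.}
For general $k$ and $r$, the natural threshold is $p=r^{-k}$. Below it, the argument of \cite{BMU19} gives $\poly(k,r)+O(\log^* n)$ rounds; see also \cite{Ber23}. For the other direction, let every variable point to one of its $r$ events at random, and let an event occur if all its $k$ variables point to it. Then $p=r^{-k}$. Avoiding these events is sinkless orientation on a biregular bipartite graph, which needs $\Omega(\log n)$ deterministic rounds for all fixed $k,r\ge2$ \cite{BBE20}. We show that just below this threshold, the dependence on $k$ and $r$ disappears.

\begin{theorem}\label{thm:below}
For every $\eps>0$ and all $k$ and $r$, every $(k,r,r^{-(1+\eps)k})$-instance can be solved deterministically in $O(\log^* n)+O_\eps(1)$ rounds.
\end{theorem}

An event can have many more variables than neighbors. The next theorem uses only the degree, at the price of a factor of two in the exponent.

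\begin{theorem}\label{thm:degree}
For $0<\eps\le1$, every instance with $p\le2^{-(2+\eps)d}$, of any rank, can be solved deterministically in $O(\log^* n+\log(1/\eps))$ rounds.
\end{theorem}

Above the threshold, we show that one simple problem is complete for all exponential criteria. An \emph{$(\eta,C)$-splitting} of a hypergraph assigns a sign $\sigma_e\in\{-1,1\}$ to each hyperedge such that $|\sum_{e\ni v}\sigma_e|\le\eta\deg(v)+C$ at every node $v$.

\begin{theorem}\label{thm:above}
For all $r$ and $\eps>0$ there is an $\eta>0$ such that the following holds for every constant $C$. If $k$ is sufficiently large in terms of $r,\eps,C$, then every $(k,r,2^{-\eps k})$-instance can be solved with $O(\log^* n)$ deterministic rounds and $O(1)$ computations of $(\eta,C)$-splittings. Each of these is on a hypergraph of rank at most $r$ in which every event simulates $O(1)$ nodes. The hidden constants depend only on $r$ and $\eps$.
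\end{theorem}

Conversely, splitting is such an LLL instance. Divide the hyperedges at each node into groups of size $k$, leaving fewer than $k$ over. Under random signs, the sum of a group exceeds $\eta k$ in absolute value with probability at most $2e^{-\eta^2k/2}$. Avoiding these events gives an $(\eta,k)$-splitting.

\paragraph{Applications.}
Since our running times ignore the rank, we can merge many variables into one at no cost in time. This gives results for criteria that are far from exponential in $d$.

\begin{corollary}\label{cor:arb}
Suppose that the dependency graph has arboricity at most $\alpha$, which is known to the nodes, and that $p\le(d+1)^{-24\alpha-8}$. Then the LLL can be solved deterministically in $O(\log n)$ rounds, for every $d$.
\end{corollary}

For instance, a fixed polynomial criterion suffices on all planar dependency graphs. The second application is a derandomization method.

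\begin{corollary}\label{cor:derand}
Suppose that an $n$-node network is given a partition into clusters of weak diameter at most $D$, such that every ball of radius $T$ meets at most $k$ clusters. Let each node have a failure event that is determined by the inputs and random bits within distance $T$ and has probability at most $n^{-8k}$. Then random bits that avoid all failures can be found deterministically in $O((D+T)\log^* n)$ rounds.
\end{corollary}

Every graph has such a partition with $D=O(T\log n)$ and $k=O(\log n)$ \cite{JLN05}. Once it is given, the overhead of derandomization is $O(\log n\log^* n)$. With a given network decomposition, the overhead is $O(\log^2 n)$ \cite{GHK18}. We do not improve the time needed to construct either structure.

\paragraph{Techniques and Limitations.}
Far below the threshold we use \emph{boosting}. We replace every variable by several independent copies. This gives a new instance with the same dependency graph and much smaller probabilities, and a solution of it yields a solution of the old instance in one round. After $O(\log^* n)$ steps the probabilities are so small that one fixed assignment works for all inputs.

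Boosting wastes a constant factor in the exponent, so near the threshold we use it only to prepare the instance. It selects a short list of values for each variable and distributes the variables over a constant number of phases. Each event then forecasts, from the earlier phases, which values would lead towards it. We prove that the phases can be chosen so that \emph{every} bad assignment is forecast well. Hence an event is avoided as soon as a sum of per-variable costs stays small. Below the threshold, each variable can keep its costs small on its own. Above the threshold, the costs have to cancel, and splitting achieves this.

Three limitations remain. First, we need slack in the exponent, so the algorithms of \cite{BMU19,BGR20} are not superseded for $p$ just below $2^{-d}$. Second, we do not know whether $2+\eps$ in Theorem~\ref{thm:degree} can be replaced by $1+\eps$. Third, we do not resolve the conjecture of Chang and Pettie \cite{CP19} that $O(\log\log n)$ rounds suffice on bounded-degree graphs under a polynomial criterion. By Theorem~\ref{thm:above}, its restriction to exponential criteria and bounded rank is equivalent to the same bound for hypergraph splitting. We know such a bound only for rank two.

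\paragraph{Related Work.}
Under a polynomial criterion, Chung, Pettie and Su \cite{CPS17} gave an $O(\log n)$-round randomized algorithm. Shattering \cite{FG17} and network decomposition \cite{RG20} give $\poly\log\log n$ rounds for small degrees, and \cite{RG20} gives $\poly\log n$ deterministic rounds. For exponential criteria, $\poly\log\log n$ rounds for all degrees follow from \cite{GHK18,RG20,Dav23}. Recently, Flin, Ghaffari, Halld\'orsson, Maus and Nolin \cite{FGH26} obtained $\poly\log\log n$ rounds for all degrees under a polynomial criterion. They use an exponential-criterion solver as a subroutine, a task that Theorem~\ref{thm:degree} performs deterministically in $O(\log^* n)$ rounds.

The idea of passing to lists repeatedly until a problem is solvable without communication comes from Linial \cite{Lin92} and from the conflict coloring algorithm of Fraigniaud, Heinrich and Kosowski \cite{FHK16}; see also \cite{MT20}. In our terms, \cite{FHK16} treats events that depend on two variables, and its running time also contains the iterated logarithm of the list size. Our boosting steps extend that method to events with any number of variables.

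The forecasts are inspired by the pinning lemma \cite{Mon08,RT12} and its use in parallel sampling \cite{AGR24}: after conditioning on random coordinates, the remaining coordinates are nearly independent on average. We need a stronger statement. It must hold for each individual assignment, with failure probability $e^{-Ck}$ for an arbitrarily large constant $C$.

\section{Warm-up: Far Below the Threshold}\label{sec:warm}

A \emph{boosting step} turns an instance $I$ into an instance $I'$ on the same nodes and has three properties.
\begin{enumerate}
\item Each variable is replaced by a tuple of independent copies of itself. The shape of the tuple is determined by the variable's description.
\item The new event of a node depends on the tuples of its old variables and is determined by its old input.
\item A solution of $I'$ can be converted into a solution of $I$ in one round.
\end{enumerate}

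\begin{lemma}\label{lem:zero}
Consider a class of instances with inputs of length at most $L$. Suppose that a fixed sequence of $T$ boosting steps turns every instance of the class into one whose events have probability at most $2^{-(L+1)}$. Then the class can be solved deterministically in $T$ rounds.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the set of all node inputs that occur in instances of the class, so $|\Sigma|<2^{L+1}$. For each variable description that appears in $\Sigma$, independently sample a value of the corresponding $T$ times boosted variable. The variables within one input have distinct descriptions. Hence the boosted event of each input in $\Sigma$ occurs with probability at most $2^{-(L+1)}$. By a union bound, some outcome of the sampling avoids all these events.

Fix such an outcome as part of the algorithm. Every node looks up the values of its boosted variables in it. Neighbors agree, because they have the same description of a shared variable. This solves the last instance without communication, and $T$ conversions solve the original one.
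\end{proof}

Our first boosting step lets every event choose among independent versions of its variables.

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Fix an integer $m\ge2$. Every node will choose an \emph{option} in $[m]=\{1,\dots,m\}$. Let $X$ be a variable that affects the set $R$ of events. Replace $X$ by a table of independent copies indexed by $[m]^R$. The value of $X$ will be the entry indexed by the options of the events in $R$.

Call an option $a$ \emph{unsafe} for a node $u$ if there are options for the neighbors of $u$ such that the event of $u$ occurs when $u$ chooses $a$. By a union bound, this has probability at most $m^dp$. Different options of $u$ use disjoint entries of all tables of $u$, so they are unsafe independently. The new event of $u$ is that all $m$ options are unsafe. It has probability at most $(m^dp)^m$. Given a solution of the new instance, each node announces a safe option, and this determines a solution of the old instance. So we have a boosting step.

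Write the bound on the probabilities as $2^{-\ell d}$. The step replaces $\ell$ by $m(\ell-\log_2m)$. For $m=2$ it doubles $\ell-2$, so $\lceil\log_2(6/\eps)\rceil$ steps lead from $\ell=2+\eps$ to $\ell\ge8$. If $\ell\ge4t$ for an integer $t\ge2$, then $m=2^t$ gives a new exponent of at least $4\cdot2^t$. After $\log^* L+O(1)$ such steps, Lemma~\ref{lem:zero} applies.
\end{proof}

The second boosting step uses lists. Give each variable of an event a list of $m$ independent samples. A \emph{selection} picks one position in each list. It is \emph{bad} if the event occurs for the selected values. Two selections are \emph{disjoint} if they pick different positions in every list.

\begin{lemma}[Veto Lemma]\label{lem:veto}
Consider an event on $j\ge1$ variables with probability at most $p$. Let $\theta>0$ and let $q\ge1$ be an integer. With probability at least $1-(p/\theta)^q$ over the lists, one can veto at most $q-1$ positions in each list such that fewer than $\theta m^j$ bad selections avoid all vetoed positions.
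\end{lemma}
\begin{proof}
Suppose that no such vetoes exist. Then for any collection of at most $q-1$ selections, at least $\theta m^j$ bad selections are disjoint from all of them. Choosing them one at a time, we find at least $(\theta m^j)^q$ sequences of $q$ pairwise disjoint bad selections. Disjoint selections use independent samples, so the expected number of such sequences is at most $(pm^j)^q$. The claim follows from Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:solver}
Every $(k,r,r^{-8k})$-instance can be solved deterministically in $\log^* L+O(1)$ rounds. For every $\eps>0$ there is an $r_0$ such that the same holds for $(k,r,r^{-(1+\eps)k})$-instances with $r\ge r_0$.
\end{lemma}
\begin{proof}
For an integer $q$, replace each variable by a list of $m=rq$ samples. The new event of a node is that it cannot eliminate all its bad selections by vetoing at most $q-1$ positions per list. By Lemma~\ref{lem:veto} with $\theta=m^{-k}$, it has probability at most $(pm^k)^q$. Given a solution of the new instance, every node announces its vetoes. At most $r(q-1)<m$ positions of a list are vetoed, and the variable takes the value at the first remaining position. No old event occurs, so this is a boosting step.

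Write the bound on the probabilities as $r^{-\ell k}$. The step replaces $\ell$ by $q(\ell-1-\log_rq)$. If $\ell\ge4t$ for an integer $t\ge2$, then $q=2^t$ gives a new exponent of at least $2^t(3t-1)\ge4\cdot2^t$. Lemma~\ref{lem:zero} now gives the first claim. For the second, take $q=\lceil16/\eps\rceil$ and $r_0=\lceil q^{2/\eps}\rceil$. One step turns $\ell=1+\eps$ into an exponent of at least $q\eps/2\ge8$.
\end{proof}

\section{Algorithms Near and Above the Threshold}

In this section we prove Theorems~\ref{thm:edge}, \ref{thm:below} and~\ref{thm:above}. We assume that every event has exactly $k$ variables, by adding private variables with a single value where necessary.

\subsection{Proof Outline}

Suppose that an event is an intersection of conditions on single variables. Then its logarithmic probability is a sum with one term per variable, and all variables can be handled at once. For a general event, the right value of a variable depends on the values of all the others. Our main lemma shows that a constant number of phases captures this dependence, up to a small error in the exponent.

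\begin{lemma}[Linearization Lemma]\label{lem:linear}
For all $r\ge2$ and $0<\delta<1$ there are constants $K$, $k_0$, $\Gamma\ge1$ and a power of two $M\ge2$ with the following property. Given a $(k,r,p)$-instance with $k\ge k_0$, the nodes can deterministically agree in $O(\log^* n)+O_{r,\delta}(1)$ rounds on a list of $M$ values and a phase $\tau_X\in[K]$ for every variable $X$.

Moreover, for every choice $x$ of one position $x_X\in[M]$ per variable, each event $u$ has a cost function $c_{u,X}\colon[M]\to[-\Gamma,\Gamma]$ for each of its variables $X$, such that:
\begin{enumerate}
\item[(i)] $u$ can compute $c_{u,X}$ from the positions chosen for its variables in phases before $\tau_X$;
\item[(ii)] $\frac1M\sum_{a\in[M]}e^{c_{u,X}(a)}=1$;
\item[(iii)] if the event $u$ occurs under $x$, then $\sum_Xc_{u,X}(x_X)\ge\ln(1/p)-\delta k$.
\end{enumerate}
\end{lemma}

We prove the lemma in Sections~\ref{sec:forecast} and~\ref{sec:linear}. First we derive the result below the threshold from it.

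\begin{proof}[Proof of Theorem~\ref{thm:below}]
We may assume $\eps\le1$. Lemma~\ref{lem:solver} handles $r\ge r_0$. So let $r<r_0$, and take the constants of Lemma~\ref{lem:linear} for $\delta=\eps/2$. All of them are bounded in terms of $\eps$.

Suppose first that $k\ge k_0$. Apply Lemma~\ref{lem:linear} and process the $K$ phases in order, one round each. For every variable $X$ of the current phase, the events affected by $X$ exchange their cost functions. By (ii), some position $a$ satisfies $\sum_ue^{c_{u,X}(a)}\le r$, where $u$ ranges over these events. We set $x_X$ to the first such position. Every cost is then at most $\ln r$, so the total cost of each event is at most
\[
k\ln r<(1+\eps)k\ln r-\delta k .
\]
By (iii), no event occurs.

If $k<k_0$, the dependency degree is $O_\eps(1)$, and we use the sequential process of \cite{BMU19}. Compute a $2$-hop coloring with $O_\eps(1)$ colors \cite{Lin92} and go through the color classes. A node of the current class fixes its remaining variables one by one. Fixing a variable at random multiplies each nonzero conditional probability by a factor with mean $1$. So for some value, the factors of the affected events sum to at most $r$, and the node picks that value. Nodes of the same color affect disjoint sets of events. At the end, every event has conditional probability at most $pr^k<1$, and hence does not occur.
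\end{proof}

\subsection{Forecasting with a Delay}\label{sec:forecast}

This subsection concerns a single event, viewed as a set $B\subseteq[M]^k$. A \emph{schedule} is a vector $\tau\in[K]^k$. A \emph{forecast} for coordinate $i$ is a function $f_i\colon[M]\to\mathbb R_{>0}$ with average $1$. It may depend on $B$, on $\tau$, and on the coordinates $x_{i'}$ of a point $x\in[M]^k$ with $\tau_{i'}<\tau_i$.

\begin{lemma}[Forecasting Lemma]\label{lem:forecast}
For all $M\ge2$, $0<\gamma\le1/2$ and $C>0$ there are $K$ and $k_0$ with the following property. For $k\ge k_0$ and every nonempty $B\subseteq[M]^k$, there are forecasts with values in $[\gamma,M]$ such that, for every $x\in B$ and a uniformly random schedule $\tau$,
\[
\Pr_\tau\Big[\sum_{i=1}^k\ln f_i(x_i)<\ln\frac{M^k}{|B|}-3\gamma k\Big]\le e^{-Ck}.
\]
\end{lemma}

If the coordinates were revealed one at a time, the chain rule would give such forecasts. We show that in a random order, a short delay costs little. One such argument gives a failure probability of $e^{-\eta^2k}$ for a small $\eta$. To reach $e^{-Ck}$, we repeat it at many nested time scales and average the forecasts.

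\begin{proof}
Set
\[
\Gamma=\ln\frac M\gamma,\quad \eta=\frac{\gamma}{6\Gamma},\quad W=\Big\lceil\frac8{\eta^2}\Big\rceil,\quad s=\Big\lceil\frac C{\eta^2}\Big\rceil,\quad K=W^s,\quad k_0=\Big\lceil\frac{4K\ln W}{\eta^2}\Big\rceil .
\]
We identify $[K]$ with $[W]^s$ in lexicographic order, so each phase $\tau_i$ has $s$ digits.

\emph{Forecasts without delay.}
Let $S\subseteq[k]$ and $i\notin S$. Let $\pi_{i,S}$ be the distribution of the $i$-th coordinate of a uniformly random element of $B$ that agrees with $x$ on $S$. If there is no such element, let $\pi_{i,S}$ be uniform. The function
\[
h_{i,S}(a)=\gamma+(1-\gamma)M\pi_{i,S}(a)
\]
has average $1$ and takes values in $[\gamma,M]$. Write $g(i,S)=\ln h_{i,S}(x_i)$, so $|g(i,S)|\le\Gamma$.

Let $x\in B$. For any order of the coordinates, let $P(i)$ be the set of coordinates that precede $i$. The chain rule gives $\prod_i\pi_{i,P(i)}(x_i)=1/|B|$. Since $\ln(1-\gamma)\ge-2\gamma$, we obtain
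\begin{equation}\label{eq:chain}
\sum_i g(i,P(i))\ge\ln\frac{M^k}{|B|}-2\gamma k .
\end{equation}

\emph{Delayed forecasts.}
Fix a scale $j\in[s]$. Group the coordinates into \emph{blocks} according to the first $j-1$ digits of their phases, and into \emph{windows} according to the first $j$ digits. Let $\rho_j$ be the order that sorts the coordinates by the first $j$ digits and breaks ties uniformly at random.

Consider a nonempty block with elements $i_1,\dots,i_b$ in this order, and let $w$ be the size of its largest window. Let $S_t$ consist of all earlier blocks together with $i_1,\dots,i_t$. For $t\le0$, it consists of the earlier blocks only. Define $D_j(i_t)=S_{t-w}$. A window occupies at most $w$ consecutive places. Hence every coordinate in $D_j(i)$ lies in an earlier window than $i$, and so has an earlier phase. Therefore
\[
f_i=\frac1s\sum_{j=1}^s\E_{\rho_j}\big[h_{i,D_j(i)}\big]
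\]
is a forecast with values in $[\gamma,M]$. Here $\E_{\rho_j}$ averages over the tie-breaking, with $\tau$ fixed.

Now fix $x\in B$. The loss caused by the delay at scale $j$ is
\[
Z_j=\sum_{\text{blocks}}\ \sum_{t=1}^b\big(g(i_t,S_{t-1})-g(i_t,S_{t-w})\big).
\]
Its average $Y_j=\E_{\rho_j}[Z_j]$ depends only on the first $j$ digits of the phases. By \eqref{eq:chain} and the concavity of the logarithm,
\begin{equation}\label{eq:loss}
\sum_i\ln f_i(x_i)\ge\ln\frac{M^k}{|B|}-2\gamma k-\frac1s\sum_{j=1}^sY_j .
\end{equation}

\emph{The loss at one scale.}
Let $\beta=\eta/(2\Gamma)$. We claim that, for any values of the first $j-1$ digits,
\begin{equation}\label{eq:moment}
\E\big[e^{\beta Z_j}\big]\le e^{2\eta^2k},
\end{equation}
where the expectation is over the $j$-th digits and the tie-breaking.

Condition on the sizes of all windows. This fixes $w$ for each block. By symmetry, the orders inside the blocks remain independent and uniformly random. Reveal them one element at a time, block by block.

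In a given block, let $R_t=\{i_t,\dots,i_b\}$. This set is known before $i_t$ is revealed, and $i_t$ is uniform in it. Write $\mu(S,R)$ for the average of $g(i,S)$ over $i\in R$, and put $a_t=\mu(S_{t-1},R_t)$. The $t$-th term of the block in $Z_j$ lies in $[-2\Gamma,2\Gamma]$ and has conditional mean $a_t-\mu(S_{t-w},R_t)$.

These means almost telescope. For $t\ge w$, the set $R_t$ arises from $R_{t-w+1}$, which has $b-t+w$ elements, by deleting $w-1$ of them. Thus
\[
\mu(S_{t-w},R_t)\ge a_{t-w+1}-\frac{2\Gamma(w-1)}{b-t+w}.
\]
For $t<w$ we use $\mu(S_{t-w},R_t)\ge-\Gamma$. In every outcome, the conditional means of the block therefore sum to at most
\begin{align*}
\sum_{t=b-w+2}^{b}a_t+\Gamma(w-1)+2\Gamma(w-1)\sum_{y=w}^b\frac1y
&\le2\Gamma w\Big(2+\ln\frac bw\Big)\\
&\le4\Gamma\sqrt{wb}\le2\Gamma\Big(\frac w\eta+\eta b\Big).
\end{align*}
The second inequality uses $2+\ln y\le2\sqrt y$ for $y\ge1$.

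Let $H$ be the sum of $w$ over all blocks. By Hoeffding's lemma, each of the $k$ centered terms contributes a factor of at most $e^{2\beta^2\Gamma^2}=e^{\eta^2/2}$ to the exponential moment. Hence
\[
\E\big[e^{\beta Z_j}\mid\text{window sizes}\big]\le\exp\big(\tfrac12\eta^2k+H+\eta^2k\big).
\]
It remains to average over the window sizes. There are at most $W^K$ ways to choose one value of the $j$-th digit for each block. For each choice, the total size of the chosen windows is binomial with parameters $k$ and $1/W$. Since $H$ is the largest of these totals,
\[
\E\big[e^H\big]\le W^K\Big(1+\frac{e-1}W\Big)^k\le\exp\Big(K\ln W+\frac{2k}W\Big)\le e^{\eta^2k/2}.
\]
This proves \eqref{eq:moment}.

\emph{Combining the scales.}
By Jensen's inequality, \eqref{eq:moment} also holds with $Y_j$ in place of $Z_j$. Revealing the digits in order gives $\E[\exp(\beta\sum_jY_j)]\le e^{2\eta^2ks}$. Since $\beta\gamma=3\eta^2$, Markov's inequality yields
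\[
\Pr\Big[\frac1s\sum_jY_j>\gamma k\Big]\le e^{2\eta^2ks-3\eta^2ks}\le e^{-Ck}.
\]
Together with \eqref{eq:loss}, this proves the lemma.
\end{proof}

\subsection{Proof of the Linearization Lemma}\label{sec:linear}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
Let $\gamma=\delta/5$ and $q=\lceil8\ln r/\gamma\rceil$. Let $M$ be the smallest power of two that is at least $rq/\gamma$, and put $\Gamma=\ln(M/\gamma)$. Take $K$ and $k_0$ from Lemma~\ref{lem:forecast} with $C=\ln(Mr^8)$. We solve two auxiliary LLL instances on the original dependency graph.

\emph{Choosing the lists.}
Give each variable a list of $m=M+rq$ independent samples, and let $\theta=pe^{\gamma k}$. The auxiliary event of $u$ is that the vetoes described in Lemma~\ref{lem:veto} do not exist. Its probability is at most $e^{-\gamma kq}\le r^{-8k}$. We choose lists that avoid all these events using Lemma~\ref{lem:solver}.

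Each node announces its vetoes. At least $M$ positions of every list survive, and we keep the first $M$ of them. Let $B_u\subseteq[M]^k$ be the set of remaining selections for which the event $u$ occurs. Since $m\le(1+\gamma)M$,
\begin{equation}\label{eq:density}
|B_u|\le\theta m^k\le p\,e^{2\gamma k}M^k .
\end{equation}

\emph{Choosing the phases.}
Give each variable an independent uniform phase in $[K]$. If $B_u$ is empty, all costs of $u$ are zero and its auxiliary event is empty. Otherwise, $u$ uses the forecasts of Lemma~\ref{lem:forecast} for $B_u$. Its auxiliary event is that \emph{some} $x\in B_u$ satisfies
\[
\sum_X\ln f_X(x_X)<\ln\frac{M^k}{|B_u|}-3\gamma k .
\]
This event depends only on the phases of the $k$ variables of $u$. By a union bound, its probability is at most $M^ke^{-Ck}=r^{-8k}$. We choose phases that avoid all these events, again using Lemma~\ref{lem:solver}.

Set $c_{u,X}=\ln f_X$. Properties (i) and (ii) hold by the definition of a forecast. If $u$ occurs under $x$, then the selection of $u$ lies in $B_u$. By \eqref{eq:density}, its total cost is at least $\ln(1/p)-2\gamma k-3\gamma k$, which is (iii).

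Both auxiliary instances have inputs of length $2^{O_{r,\delta}(L)}$. So each is solved in $\log^* L+O_{r,\delta}(1)$ rounds.
\end{proof}

\subsection{Above the Threshold}

By (ii) and Jensen's inequality, every cost function has average at most zero. Splitting lets us round these averages with almost no loss.

\begin{proof}[Proof of Theorem~\ref{thm:above}]
We may assume $\eps\le1$. Apply Lemma~\ref{lem:linear} with $\delta=\eps/4$, and set $\eta=\delta/(3\Gamma\log_2M)$. Process the phases in order. At the start of a phase, the cost functions of its variables are known. A variable that affects only one event takes a position of nonpositive cost. For the other variables, we choose the $\log_2M$ bits of their positions one bit at a time.

For an event $u$ and a variable $X$, consider the average of $c_{u,X}$ over the positions that agree with the bits chosen so far. It starts at a nonpositive value and ends at the actual cost. Encode the next bit of $X$ as a sign $\sigma_X$. Choosing it changes the average by $\sigma_Xa_{u,X}$, where $a_{u,X}\in[-\Gamma,\Gamma]$ is known to $u$.

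Replace $u$ by at most $2\Gamma/\eta+2$ copies, one for each value of $\lfloor a_{u,X}/\eta\rfloor$. Each variable $X$ becomes a hyperedge that contains the appropriate copy of each of its events. Take the signs from an $(\eta,C)$-splitting of this hypergraph. At a copy of degree $D$, all the numbers $a_{u,X}$ are within $\eta$ of one number of absolute value at most $\Gamma+\eta$. Therefore
\[
\sum_X\sigma_Xa_{u,X}\le(\Gamma+\eta)(\eta D+C)+\eta D\le3\Gamma\eta D+2\Gamma C .
\]
Sum this over all copies, bits and phases. The total cost of $u$ is at most
\[
3\Gamma\eta k\log_2M+C'=\delta k+C',\qquad\text{where } C'=K\log_2M\cdot\Big(\frac{2\Gamma}\eta+2\Big)\cdot2\Gamma C .
\]
The constant $C'$ does not depend on $k$. Since $\eps\ln2>2\delta$, the total cost is smaller than $\eps k\ln2-\delta k$ for all sufficiently large $k$. By (iii), no event occurs. We used $K\log_2M$ splittings.
\end{proof}

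For graphs, splitting is solved optimally by Ghaffari, Hirvonen, Kuhn, Maus, Suomela and Uitto \cite{GHK20}. Appendix~\ref{app} recalls their argument in the form we need.

\begin{lemma}[\cite{GHK20,GS17}]\label{lem:split}
For every fixed $\eta>0$, an $(\eta,12)$-splitting of a graph of any degree can be computed in $O(\log n)$ deterministic rounds and in $O(\log\log n)$ randomized rounds.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Isolated events are handled locally. Merge all variables shared by the same two events into one. Merge the private variables of each event into one of its shared variables. The result is a $(d,2,2^{-cd})$-instance. Part (a) is Theorem~\ref{thm:below} with $\eps=c-1$. Part (b) follows from Theorem~\ref{thm:above} with $\eps=c$ and from Lemma~\ref{lem:split}.
\end{proof}

\subsection{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:arb}]
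Compute an acyclic orientation with outdegree at most $3\alpha$ in $O(\log n)$ rounds \cite{BE10}. The events affected by a variable form a clique. Assign the variable to the sink of this clique, and merge all variables assigned to the same node.

An event now depends only on its own merged variable and those of its out-neighbors. A merged variable affects at most $d+1$ events, which are pairwise within distance two. This is a $(3\alpha+1,d+1,p)$-instance, and Lemma~\ref{lem:solver} solves it in $O(\log^* n)$ further rounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:derand}]
Treat all random bits of a cluster as one variable. This gives a $(k,n,n^{-8k})$-instance. Events that share a variable are within distance $D+2T$, so one round on the dependency graph takes $O(D+T)$ rounds. Apply Lemma~\ref{lem:solver}.
\end{proof}

\appendix
\section{Deferred Proof}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
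We use the following result of \cite{GS17}, in the form stated in \cite[Section 2]{GHK20}. The edges of a multigraph can be oriented so that every node of degree at least three has an outgoing edge. This takes $O(\log n)$ deterministic rounds or $O(\log\log n)$ randomized rounds. If we first divide the edges at each node into groups of three, then a node of degree $D$ obtains at least $\lfloor D/3\rfloor$ outgoing edges.

Each node now pairs up its outgoing edges and replaces every pair by one virtual edge between the two heads. Its degree drops to at most $D-2\lfloor D/6\rfloor\le2D/3+2$. Any loops that arise are set aside. After $j$ repetitions, the original edges are partitioned into trails of length at most $2^j$, and a node of original degree $D$ has at most $(2/3)^jD+6$ ends of non-closed trails. Choose $j=O(1+\log(1/\eta))$ with $(2/3)^j\le\eta$, and orient each trail consistently. Then the indegree and outdegree of every node differ by at most $\eta D+6$. The virtual edges have constant length, so the running time grows by only a constant factor.

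To obtain signs, first replace each node by two copies. One takes the edges to neighbors with larger identifiers, and the other takes the rest. Orient the resulting graph as above. Give an edge the sign $+1$ if it points to the endpoint with the larger identifier, and $-1$ otherwise. At each copy, the absolute value of the sum of the signs equals the difference between indegree and outdegree. Adding the two copies gives the bound $\eta\deg(v)+12$.
\end{proof}

\end{document}
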